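\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\op}{\operatorname}
\newcommand{\C}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\newcommand{\FF}{\mathbb F}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fL}{\mathfrak L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\sH}{\mathsf H}
\newcommand{\sI}{\mathsf I}
\newcommand{\sR}{\mathsf R}
\newcommand{\del}{\partial}
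\newcommand{\dbar}{\bar\partial}
\newcommand{\Obs}{\op{Obs}}
\newcommand{\Kos}{\op{Kos}}
\newcommand{\Sym}{\op{Sym}}
\newcommand{\End}{\op{End}}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\Res}{\op{Res}}
\newcommand{\Fil}{\op{Fil}}
\newcommand{\str}{\op{str}}
\newcommand{\gr}{\op{gr}}
\newcommand{\St}{\mathrm{St}}

\begin{document}

\title{The local operators of holomorphic $BF$ theory at finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The holomorphic twist of a four-dimensional $\cN=1$ theory retains the cohomology of the local operators with respect to one supercharge $Q$.
The numerical invariants of the twist are well understood.
The Euler characteristic of this cohomology is the supersymmetric index, and Williams \cite{W} has identified the central charges $a,c$ with anomalies for the action of holomorphic vector fields.
The cohomology itself is much harder to compute.
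In a gauge theory one must deal both with the trace relations among $N\times N$ matrices and with corrections to $Q$ at every loop order.

The basic example is pure supersymmetric Yang--Mills theory with gauge group $SU(N)$, whose twist is holomorphic $BF$ theory on $\C^2$ \cite{ESW}.
There is no matter to cancel the mixed anomaly computed in \cite{W}, and Budzik, Gaiotto, Kulp, Williams, Wu, and Yu \cite{BGKWWY} found that at one loop it removes most of the classical operators.
They call this \textit{holomorphic confinement}.
They computed the cohomology in the planar limit, for $SU(2)$ up to fourteen derivatives, and for $SU(3)$ up to five.
They also noticed that the $SU(2)$ classes outside the chiral ring seem to have the right charges to be paired by instantons.
The loop corrections to $Q$ are studied further in \cite{BK,LLC}, and Khan \cite{Khan} has solved the analogous problem for the holomorphic-topological twist of the $\cN=2$ theory with gauge group $SU(2)$.
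For the $\cN=1$ theory we know of no formula, proved or conjectured, for any $N\geq2$.

In this paper we compute this cohomology for every $N$, with any number of derivatives and to all loop orders.
The main result, theorem \ref{thm:main}, says that it is the cohomology of the Koszul complex
\begin{equation}\label{eqn:kos}
\Kos_N=\C[x_1,x_2,\ldots]\otimes\Lambda[\xi_{i,m}: 1\leq i\leq N,\ m\geq1],
\qquad
\xi_{i,m}\mapsto\sum_{m_1+\cdots+m_i=Nm}x_{m_1}\cdots x_{m_i}.
\end{equation}
Here $x_m$ has degree $2$ and weight $m$, while $\xi_{i,m}$ has degree $2i-1$ and weight $Nm$.
The class $x_1$ is the gaugino bilinear, and $\xi_{N,1}$ imposes the chiral ring relation $x_1^N=0$ of \cite{CDSW}.
The higher Koszul homology accounts for all of the classes that exist only because of trace relations, which are called fortuitous in \cite{CL}.
If the one relation $x_1^N=0$ is deformed to $x_1^N=\Lambda$, then exactly $N$ classes survive.
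So the pairing of charges noticed in \cite{BGKWWY} holds for all $N$ and in all weights.

Two points about scope should be made at the outset.
We define the all-loop differential by canonical quantization on $S^3$, using the mode expansion of \cite{Zeng}, and we do not compare it term by term with the Feynman integrals of \cite{BK,LLC}.
Also, the result is perturbative: we do not derive the deformation by $\Lambda$ from a path integral.

The idea of the proof is to replace vector bundles of rank $N$ by two-term complexes of rank $N$.
For these there are no trace relations, and the operators can be computed as at infinite rank.
The price is that a complex on the disk may contain pointlike instantons.
We remove them using a resolution by $D$-modules, and we evaluate each term of the resolution using the fact that a Hecke modification at the origin is invisible on the punctured disk.
Hecke correspondences of this kind go back to \cite{Nak,Bar}.
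The idea of resolving trace relations by auxiliary sectors comes from the giant graviton expansion \cite{GL,Lee,BG}.

In section \ref{s:model} we define the complex of local operators, and in section \ref{s:infinite} we compute it at infinite rank.
Section \ref{s:coeff} introduces coefficients in a $D$-module.
The Hecke recursion is proved in section \ref{s:hecke}, and the main theorem in section \ref{s:koszul}.
Finally, in section \ref{s:examples} we draw some consequences and work out the example of $SU(2)$.

\tableofcontents

\section{A model for the local operators}\label{s:model}

\subsection{Modes on the three-sphere}

Let $\cO=\C[z_1,z_2]$ and $\fm=(z_1,z_2)$.
We use the following commutative dg model for derived functions on $\C^2-0$, see \cite{FHK}:
\[
\cA^0=\cO[\bar z_1,\bar z_2]/(z_1\bar z_1+z_2\bar z_2-1),\quad \cA^1=\cA^0\omega,\quad
\dbar\bar z_1=-z_2\omega,\quad\dbar\bar z_2=z_1\omega .
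\]
It carries actions of $GL_2$ and of the translations $\del_1,\del_2$.
It also has a trace $\oint\colon\cA^1\to\C$, which is a nonzero multiple of the average over $S^3$.

The representation of highest weight $(a,-b)$ occurs once in $\cA^0$ for $a,b\geq0$, and once in $\cA^1$ for $a\geq-1$, $b\geq1$.
The differential identifies the common summands.
Hence there is a unique equivariant contraction, with homotopy $h$, onto the cohomology $H=H^0\oplus H^1$.
Here $H^0=\cO$, and $H^1$ is its graded dual.
A translation commutes with $\dbar$ and either lowers $a$ or raises $b$, so it commutes with the contraction.

Let $\fg$ be a finite-dimensional graded Lie algebra with a nondegenerate invariant form.
Homotopy transfer makes $\fL=\fg\otimes H$ a cyclic $L_\infty$ algebra \cite{Kaj,Zeng}.
Write a point of $\fL[1]$ as $c+j$, according to $H=H^0\oplus H^1$.
The coordinates are $c_\alpha=\del^\alpha c(0)$, for multi-indices $\alpha$, and the dual coordinates $j_\alpha$.
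We abbreviate $\psi=\del_1c(0)$ and $\chi=\del_2c(0)$.
The $L_\infty$ structure is a function
\[
\Theta=\sum_{\ell\geq0}\Theta_\ell(c,j),\qquad\{\Theta,\Theta\}=0,\qquad \Theta_0=\tfrac12\oint\langle j,[c,c]\rangle .
\]
The term $\Theta_\ell$ is a sum over trivalent trees with $\ell$ internal edges, each labeled by $h$.
It is quadratic in $c$ and has degree $\ell+1$ in $j$.

\begin{lem}\label{lem:theta}
Each $\Theta_\ell$ is translation invariant, and for $\ell\geq1$ it does not involve $c_0$.
The part of $\Theta_1$ involving no $j_\alpha$ other than $j_0$ is a nonzero multiple of $\langle[\psi,j_0],[\chi,j_0]\rangle$.
\end{lem}
\begin{proof}
Translations and $\op{ad}c_0$ commute with the contraction.
This gives the first claim, and also the second, since $h^2=0$ and $h|_H=0$.
For the last, $\Theta_1=\pm\frac12\oint\langle[c,j],h[c,j]\rangle$.
When $j=j_0\omega$, equivariance forces both copies of $c$ to be linear in $z$.
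Now use $h(z_1\omega)=\bar z_2$ and $h(z_2\omega)=-\bar z_1$.
\end{proof}

\subsection{The BRST operator}

After the acyclic modes are eliminated, the phase space of holomorphic $BF$ theory on $S^3$ is $T^*(\fL[1])$, and the BRST charge is the vector field $\{\Theta,-\}$.
The vacuum module consists of the distributions on $\fL[1]$ supported on $j=0$, that is, on the fields which extend across the origin.
Concretely, it is the free graded commutative algebra
\[
\FF=\C[c_\alpha,b_\alpha],\qquad j_\alpha=\del/\del b_\alpha ,
\]
where $b_\alpha=\del^\alpha b(0)$ are the derivatives of a second $\fg$-valued field.
We refer to the $c_\alpha,b_\alpha$ as letters.
The normally ordered BRST charge is
\begin{equation}\label{eqn:Q}
Q=[d,\Theta]=\sum_\ell Q_\ell,\qquad Q_\ell=[d,\Theta_\ell],\qquad d=\sum_\alpha b_\alpha\frac{\del}{\del c_\alpha}.
\end{equation}
This is the form of Brylinski's differential \cite{Bry}.
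For functions $f,g$ of $(c,j)$ one has $[[d,f],g]=\pm\{f,g\}$.
Therefore $Q^2=d^2=[Q,d]=0$.

The operator $Q_\ell$ is the $\ell$-loop correction, and the normalization of $\oint$ plays the role of $\hbar$.
It can be changed by rescaling $b$.
The tree-level term $Q_0c=\frac12[c,c]$, $Q_0b=[c,b]$ is the Chevalley--Eilenberg differential of $\fg\otimes\cO[\epsilon]$, with $\epsilon$ odd.
By lemma \ref{lem:theta}, $[Q,\del/\del c_0]$ is the adjoint action of $\fg$.

The \textit{degree} of $c$ is one and that of $b$ is zero, in addition to any internal degree in $\fg$.
The \textit{weight} is
\[
w(c_\alpha)=|\alpha|/2,\qquad w(b_\alpha)=1+|\alpha|/2 .
\]
The group $GL_2$ acts, with $b$ twisted by the character $\det$ of $\del_1\wedge\del_2$.
The operator $Q$ is equivariant, of degree one and weight zero, while $d$ has degree $-1$ and weight one.

\begin{dfn}
The complex of \textit{local operators} $\Obs_N$ is the subcomplex of $(\FF,Q)$, for $\fg=\mathfrak{sl}_N$, consisting of the $SL_N$-invariant elements which do not involve $c_0$.
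\end{dfn}

\section{Operators at infinite rank}\label{s:infinite}

\subsection{Supertraces}

Fix $N\geq2$.
Let $V=V^{-1}\oplus V^0$ with $\dim V^{-1}=k$ and $\dim V^0=N+k$, and let $\fg=\mathfrak{gl}(V)=\mathfrak{sl}(V)\oplus\C$.
The central variables $\str c_\alpha,\str b_\alpha$ do not occur in $Q$.
Unless stated otherwise we set all of them to zero, except for $\str c_0$.

Let $\Obs_\infty\subset\FF$ be spanned by the products of supertraces of words in the letters other than $c_0$.
When $k$ is large compared with the weight there are no trace relations, and $V$ enters the formula for $Q$ only through $\str1=N$.
So $\Obs_\infty$ does not depend on $k$, and setting $k=0$ gives a cochain map $\Obs_\infty\to\Obs_N$.

Let $p$ be the number of letters $b_\alpha$, so that $Q_\ell$ lowers $p$ by $\ell$.
Define the \textit{defect}
\[
\delta=2w-2p-\deg .
\]
Within a supertrace, the letters $b_0,\psi,\chi$ contribute zero to the defect, and all other letters contribute positively.

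Let $\sR=H^\bullet(\Obs_\infty,Q_0)$.
By the Loday--Quillen--Tsygan theorem \cite{LQ,Ts}, it is free on the dual of the reduced cyclic homology $\Omega_{\cO[\epsilon]}/(\C+\mathrm d\Omega_{\cO[\epsilon]})$, with the central variables removed.
As in \cite{BGKWWY}, the generators are
\[
A_{m+1}=\str b^{m+1},\quad B_{m,\alpha}=\str b^m\del_\alpha c,\quad C_{m-1}=\str b^{m-1}\del_1c\,\del_2c\qquad(m\geq1,\ \alpha=1,2)
\]
together with all of their derivatives.
On diagonal matrices these become power sums of linearly independent differential polynomials.
Hence restriction to diagonal matrices is injective on $\sR$ for large $k$.

\subsection{The one-loop differential}

The master equation gives $\{\Theta_0,\Theta_1\}=0$ and $\{\Theta_1,\Theta_1\}=-2\{\Theta_0,\Theta_2\}$.
So $\Theta_1$ induces an operator $\theta$ on $\sR$, and the differential $d_1$ induced by $Q_1$ satisfies
\begin{equation}\label{eqn:d1}
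d_1=[d,\theta],\qquad[d_1,\theta]=0 .
\end{equation}
The operator $\theta$ commutes with translations, and it is a derivation.
Indeed, its failure to be a derivation on $f\cdot g$ is given by $\Theta_1(c,c,\del f/\del b,\del g/\del b)$.
At a diagonal point the gradient of an invariant function is diagonal, and $\Theta_1$ vanishes on commuting arguments.

Define elements $r_m,x_m\in\sR$ by
\begin{equation}\label{eqn:lambda}
\lambda(y)=y^N\exp\Big(-\sum_{n\geq2}\frac{A_n}{ny^n}\Big),\qquad
\lambda(y(\zeta))=\zeta^N,\quad y(\zeta)=\zeta+\sum_{m\geq1}r_m\zeta^{-m},\qquad x_m=\theta r_m .
\end{equation}
Up to normalization, the $r_m$ are the Hamiltonian densities of the dispersionless KP hierarchy.
Writing $\equiv$ for equality modulo decomposables, we have $r_m\equiv A_{m+1}/(N(m+1))$.

\begin{lem}\label{lem:burgers}
One has $x_m\equiv C_{m-1}$, $d_1x_m=0$, and $(d_1+d)(r_m-x_m)=0$.
\end{lem}
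\begin{proof}
Let $a_i,\psi_i,\chi_i$ be the diagonal entries of $b_0,\psi,\chi$, let $e_i=\pm1$ be their signs in the supertrace, and write $a_{il}=a_i-a_l$ and so on.
The classes $A,B,C$ are the components of $\str f(\Phi)$, where $f$ is a polynomial and $\Phi=b_0+\epsilon_1\psi+\epsilon_2\chi$ with odd parameters $\epsilon_1,\epsilon_2$.
Expand to second order in the off-diagonal entries of $b_0$ and apply lemma \ref{lem:theta}.
For a suitable normalization of $\oint$, the result on the diagonal is
\[
\theta\str f(\Phi)=\frac12\sum_{i\neq l}e_ie_l\,\psi_{il}\chi_{il}\frac{f'(\Phi_i)-f'(\Phi_l)}{\Phi_{il}} .
\]
Since $\psi_{il}\chi_{il}(\Phi_{il}-a_{il})=0$, the operator $\theta$ acts on $A,B,C$ as the vector field $\sum_{i\neq l}e_l\psi_{il}\chi_{il}\,a_{il}^{-1}\,\del/\del a_i$.

Let $\mathsf a,\mathsf b_1,\mathsf b_2,\mathsf c$ be the series $\sum_ie_iu_i/(y-a_i)$ with $u_i=1,\psi_i,\chi_i,\psi_i\chi_i$ respectively.
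Put $\mathsf v=\mathsf b_1\mathsf b_2/\mathsf a$ and $\mathsf x=\mathsf c-\mathsf v$.
Symmetrizing in $i,l$ gives
\[
\theta\log\lambda=-\mathsf a\mathsf x,\qquad
\theta\mathsf b_\alpha=-(\mathsf b_\alpha\mathsf c)'=-(\mathsf b_\alpha\mathsf x)',\qquad
\theta\mathsf c=-\tfrac12(\mathsf c^2)' ,
\]
where the prime is $\del_y$.
Since $\mathsf a=(\log\lambda)'$, each of $\mathsf a,\mathsf b_1,\mathsf b_2$ solves $(\theta+\mathsf x\del_y)u=-\mathsf x'u$, and hence so does $\mathsf v$.
As $\mathsf v^2=0$, we get $\theta\mathsf x=-\mathsf x\mathsf x'$.

Applying $\theta$ to $\lambda(y(\zeta))=\zeta^N$ gives $\theta y(\zeta)=\mathsf x(y(\zeta))$, so $x_m\equiv C_{m-1}$.
Applying it again gives $\theta^2y(\zeta)=\theta\mathsf x+\mathsf x'\mathsf x=0$.
Finally $dr_m=0$, so \eqref{eqn:d1} gives $d_1r_m=dx_m$ and $d_1x_m=\frac12d\theta^2r_m=0$.
\end{proof}

Let $\sI\subset\sR$ be the ideal generated by the $A$'s, the $B$'s, and all derivatives.
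It contains every element of positive defect, and $\sR/\sI=\C[x]=\C[x_1,x_2,\ldots]$.
Since $d_1$ raises the defect by one, its image lies in $\sI$.

\begin{prop}\label{prop:infinite}
The projection $(\sR,d_1)\to\C[x]$ is a quasi-isomorphism, and $H^\bullet(\Obs_\infty)\cong\C[x]$.
\end{prop}
\begin{proof}
We have $m\,dC_{m-1}=\del_1B_{m,2}-\del_2B_{m,1}$ and $(m+1)\,dB_{m,\alpha}=\del_\alpha A_{m+1}$.
There are no generators of degree three, so $\theta B_{m,\alpha}\equiv0$.
Thus
\[
d_1A_{m+1}\equiv\tfrac{N(m+1)}m(\del_1B_{m,2}-\del_2B_{m,1}),\qquad d_1B_{m,\alpha}\equiv-N\del_\alpha C_{m-1}.
\]
For each $m$ this is the Koszul resolution of $\C\cdot C_{m-1}$ over $\C[\del_1,\del_2]$.
Filtering by polynomial degree proves the first claim.
The second follows because $\C[x]$ is even.
\end{proof}

The linear part of $d_1$ is the planar differential of \cite{BGKWWY}.
The operator $B_{1,\alpha}$ is the stress tensor, and its failure to be closed is the mixed anomaly of \cite{W}.

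\section{Coefficients on the stack of complexes}\label{s:coeff}

\subsection{Operators with coefficients}

Write $c_0=T+\gamma+\eta$ for the components in $\fg^1,\fg^0,\fg^{-1}$.
They have degrees $0,1,2$.
In particular $T$ is the coordinate on $X=\Hom(V^{-1},V^0)$, and $Q$ and $d$ are differential operators on $X$.
Let $G=GL(V^{-1})\times GL(V^0)$, let $\St$ be the variety of pairs of injections $V^i\to\C^{k'}$, and put
\[
U=(X\times\St)/G,\qquad \sH=H^\bullet(BGL_k).
\]
From now on we fix a bound on weights and degrees, take $k$ large compared with this bound, and take $k'$ large compared with $k$.
\textit{All statements about cohomology are made in this stable range.}

Let $(\cN,F)$ be a filtered left $D_U$-module, with pullback $\widetilde\cN$ to $X\times\St$.
Define
\[
\cK(\cN)=\big(\widetilde\cN\otimes_{\cO_X}\FF\otimes_{\cO_\St}\Omega^\bullet_\St,\ Q+\mathrm d_\St\big)_{G\text{-basic}},\qquad
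\Obs(\cN)=R\Gamma(U,\cK(\cN)),
\]
using a fixed affine cover of $U$.
Basic means invariant and killed by the contractions, each of which is the sum of $\del/\del\gamma$ and the usual contraction on $\St$.
Setting $\gamma=0$ identifies $\cK(\cN)$ with the tensor product of $\cN$ and a graded vector bundle, so the construction is exact and extends to complexes.
For a single module $\cN$, the weight $w$ part lies in degrees $\geq-w$.

We filter $\cK(\cN)$ by
\[
p=(\text{level in }F)+\#b-\#\gamma-\#\eta-(\text{form degree on }\St).
\]
Each $j_\alpha$ lowers $p$ by one, and each component of $\rho=\del/\del c_0$ raises it by at most one.
In $Q$, every term containing a letter $b$ also contains a $j$.
The coefficient of $\rho$ is $\frac12[c_0,c_0]$ plus terms containing a $j$, and $[T,T]=0$.
So the differential preserves the filtration.
For a good filtration $F$, the filtration by $p$ is exhaustive and bounded below in each weight and degree.
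We write
\[
E_1(\cN)=H^\bullet(\gr\Obs(\cN))
\]
for the first page of the resulting convergent spectral sequence, and $d_1$ for its differential.
The defect is defined on $E_1(\cN)$ by the same formula as before.

We apply this to complexes of mixed Hodge modules \cite{Saito}.
We use the six operations, the decomposition theorem, and the strictness of morphisms for $F$.
Our normalization is that $\QQ=\QQ_U$ corresponds to $\cO_U$ in degree zero and level zero.
There is then a filtered cochain map $\Obs_\infty\to\Obs(\QQ)$.
Tensoring with $\LL=\QQ(-1)[-2]$ raises the degree by two and lowers $p$ by one.
We write $\langle1\rangle$ for the twist by $\det$ which raises both $w$ and $p$ by one.
Both operations preserve the defect.

\subsection{Recovering finite rank}

Let $\iota\colon U^\circ\to U$ be the open set where $T$ is injective.

\begin{prop}\label{prop:open}
There is a quasi-isomorphism $\Obs(\iota_*\QQ)\simeq\sH\otimes\Obs_N$, compatible with the maps from $\Obs_\infty$.
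\end{prop}
\begin{proof}
Fix an injective $T_0$, so that $V=\C^N\oplus(\C^k\xrightarrow{1}\C^k)$.
Let $G'=GL_N\times GL_k$ be the Levi factor of its stabilizer, and let $\widehat\FF$ be the completion of $\FF$ at $T=T_0$.
Restriction gives a map
\[
\Obs(\iota_*\QQ)\to R\Gamma\big(\St/G',(\widehat\FF\,\widehat\otimes\,\Omega^\bullet_\St)_{G'\text{-basic}}\big).
\]
Filter both sides by $G$-horizontal degree.
The graded pieces on the left are $R\Gamma(U^\circ,\mathcal V)$ for vector bundles $\mathcal V$.
Those on the right are de Rham complexes relative to $U^\circ$, with coefficients in $\mathcal V$, of the formal neighborhood of $\St/G'$ in $(X\times\St)/G'$.
Since $\St/G'\to U^\circ$ is a bundle of affine spaces, the map is a quasi-isomorphism by the Poincar\'e lemma.

After the shift $c_0\mapsto c_0+T_0$, the differential on $\widehat\FF$ is $L+Q$, where $L$ is the adjoint action of $T_0$.
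This is a double complex: $L$ raises the internal degree by one, and $Q$ raises the number of letters $c$ by one.
It is complete in the second direction.
By the K\"unneth formula, the cohomology of $L$ is the module $\FF$ for $V=\C^N$.
It lies in internal degree zero, and $\Theta$ acts on it through its restriction to $\mathfrak{gl}_N$.
Truncating with respect to $L$ at internal degree zero therefore gives a zigzag of quasi-isomorphisms from $\widehat\FF$ to this module, compatible with $G'$ and its contractions.

On the latter module $GL_k$ and its contractions act trivially, and $\gamma$ is a connection for $GL_N$.
Since $\St$ is highly connected, we obtain $\sH\otimes\Obs_N$.
A product of supertraces is $L$-closed of internal degree zero, and the zigzag takes it to the same product of traces.
\end{proof}

\subsection{The geometry of the first page}

Let $\cP$ be the stack of perfect complexes $\cE$ of rank $N$ and amplitude $[-1,0]$, see \cite{TV}.
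It is smooth, with tangent complex $T_\cP=\End(\cE)[1]$.
The stratum where the \textit{corank} $\dim H^{-1}(\cE)$ equals $r$ has codimension $r(N+r)$.
The complex $(V,T)$ defines a smooth map $\pi\colon U\to\cP$.

For $n\geq0$ there are two relative Grassmannians $f_n^\pm\colon\cG_n^\pm\to\cP$.
The stack $\cG_n^+$ classifies maps $\cE\to S$ which are surjective on $H^0$, and $\cG_n^-$ classifies maps $S[1]\to\cE$ which are injective on $H^{-1}$.
In both cases $S$ is a vector bundle of rank $n$.
Both stacks are smooth, and proper over $\cP$.
Their relative tangent complexes are $\Hom(\op{fib}(\cE\to S),S)$ and $\Hom(S[1],\cE/S[1])$.
So the relative dimensions and relative canonical bundles are
\begin{equation}\label{eqn:canonical}
\dim f_n^\pm=n(\pm N-n),\qquad K_{f_n^\pm}=(\det\cE)^n\otimes(\det S)^{-N}.
\end{equation}
We use the same symbols $f^\pm_n$ for the base changes to $U$.

Let $f\colon\cG\to\cP$ be one of these maps.
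Let $J_\cG$ be the stack of perfect complexes $\cF$ on the formal two-disk $D$, with $\cF|_0\in\cP$, together with a lift of $\cF|_0$ to $\cG$.
On $J_\cG$ define the normal complex of restriction to the punctured disk:
\[
\mathsf N_\cG=\op{cone}\big(T_{J_\cG}\to R\Gamma(D-0,\End\cF)[1]\big).
\]
In the next statement we restore the central variables.
This simply tensors $E_1(\cN)$ and $\sR$ with the free algebra on those variables.

\begin{prop}\label{prop:geometry}
With the central variables restored, there is a $GL_2$-equivariant isomorphism
\[
E_1(f_*\QQ)\cong\sH\otimes H^\bullet\big(J_\cG,\ \Sym\mathsf N_\cG\otimes K_f[-\dim f]\big).
\]
Here $\Sym^a$ has $p=a-\dim f$, and $\sH^{2i}$ has weight zero and $p=-i$.
\end{prop}
\begin{proof}
\textit{Step 1: the graded differential.}
The terms of the differential which do not lower $p$ are:
\begin{enumerate}
\item $\mathrm d_\St+[T,\gamma]\,\del/\del T+[T,\eta]\,\del/\del\gamma$;
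\item the action of $Q_0$ on the letters other than $c_0$, with $c_0$ replaced by $T$;
\item the part of $Q_1$ containing $\rho$, which replaces a letter $b_\alpha$ by an expression quadratic in the $c_\beta$, $\beta\neq0$, and linear in $\rho$.
\end{enumerate}
The operators $\rho$ commute, and with the differential $[T,-]$ they generate $\Sym\pi^*T_\cP$.
The relative cotangent complex $\Omega_{U/\cP}$ is $\Omega^1_\St\to(\fg^{-1})^*$, in degrees $0,1$.
So $\gr\cN$, the forms on $\St$, and $\gamma,\eta$, with the differential (1), make up the Koszul complex computing
\[
\op{DR}_{U/\cP}(\gr\cN):=R\mathcal Hom_{\Sym T_U}(\Sym\pi^*T_\cP,\gr\cN).
\]
Let $\cS$ be the dg algebra freely generated by $\rho$ and the letters other than $c_0$, with the differential given by $\rho\mapsto[T,\rho]$, (2), and (3).
It is built from $\End\cE$ by tensor operations and the bracket, so it is defined on $\cP$.
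We have shown that
\begin{equation}\label{eqn:gr}
\gr\cK(\cN)=\cS\otimes_{\Sym T_\cP}\op{DR}_{U/\cP}(\gr\cN).
\end{equation}

Laumon's formula for the associated graded of a proper direct image \cite{Laumon} states that $\gr f_*\QQ=\pi^*\cM$, where
\[
\cM=Rf_*\big(\Sym(T_f[1])\otimes K_f[-\dim f]\big),
\]
and that vector fields act through $f^*T_\cP\to T_f[1]$.
Hence $\op{DR}_{U/\cP}(\pi^*\cM)$ has a natural increasing filtration by $\Sym T_\cP$-modules, with quotients $\Omega^i_{U/\cP}[-i]\otimes\pi^*\cM$.

\textit{Step 2: descent to $\cP$.}
The bundle $V^{-1}$ gives a map $U\to\cP\times BGL_k$.
If $U$ is replaced by $\cP\times BGL_k$, the cohomology of \eqref{eqn:gr} becomes $\sH\otimes H^\bullet(\cP,\cS\otimes_{\Sym T_\cP}\cM)$.
We claim that pullback to $U$ is an isomorphism in the stable range.
By the filtration above, it is enough to check this after base change to $\cG$, for relative forms with coefficients in
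\[
\Sym^a(T_f[1])\otimes K_f\otimes\End(\cE)^{\otimes s},
\]
where $s$ is bounded and $a$ is arbitrary.

The stack $X/G$ is open in the linear stack of maps $\cE\to V^{-1}[1]$ over $\cP\times BGL_k$.
It is the locus where the map is injective on $H^{-1}$.
The center of $GL_k$ acts trivially on the coefficients, and with nonzero weights on the nonconstant functions and forms along the fibers.
So passing to the linear stack does not change the cohomology.
Over the stratum of corank $r$, the complement of the open locus has codimension at least
\[
(r-n)(N+r)+\max(k-r+1,0).
\]
The fibers of $\Sym^a(T_f[1])$ there lie in degrees $\geq-n(N+r)$, and those of $\Omega^i[-i]$ in degrees $\geq0$.
So, up to a constant, local cohomology along the complement vanishes in degrees below
\[
\min_r\big((r-2n)(N+r)+\max(k-r+1,0)\big),
\]
which tends to infinity with $k$.
In the same way, $U$ is open in the vector bundle $\Hom(V^{-1}\oplus V^0,\C^{k'})$ over $X/G$.
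The center $\C^\times\subset G$ scales this bundle, and the complement of $U$ has codimension greater than $k'-N-k$.
This proves the claim.

\textit{Step 3: the algebra $\cS$.}
The subspace $\{j=0,\ c_0=T\}$ of $\fL[1]$ is preserved by the vector field $\{\Theta,-\}$.
Its normal directions are $b$ and $\rho$, and the differential of $\cS$ is the linearization of the vector field along it.
The transfer morphism $\fL\to\fg\otimes\cA$ is the inclusion on $\fg\otimes\cO$, so its derivative gives a quasi-isomorphism
\[
\cS\simeq C^\bullet\big(\End\cE\otimes\fm,\ \Sym\mathsf N'\big),\qquad \mathsf N'=\End\cE\otimes(\cA/\fm)[1].
\]
Under it, $\rho$ corresponds to the constants $T_\cP\subset\mathsf N'$.
The pronilpotent dg Lie algebra $\End\cE\otimes\widehat\fm$ controls the extensions of $\cE$ to $D$, so its cochains compute the direct image along $J_\cP\to\cP$.
On $J_\cP$, the complex $\mathsf N'$ is the cone of $T_{J_\cP/\cP}\to R\Gamma(D-0,\End\cF)[1]$.
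Its pushout along $T_\cP\to T_f[1]$ is $\mathsf N_\cG$, and the projection formula finishes the proof.
\end{proof}

\begin{cor}\label{cor:zero}
The map $\Obs_\infty\to\Obs(\QQ)$ induces $E_1(\QQ)\cong\sH\otimes\sR$.
\end{cor}
\begin{proof}
By the case $n=0$ of the proposition, it suffices to show that $R\Gamma(\cP,\End(\cE)^{\otimes s})$ is the group algebra of the symmetric group $S_s$.
Arguing as in step 2, now with the scalars in $\op{Aut}\cE$, we may replace $\cP$ by the stack of maps $\C^M\to\cE$ which are surjective on $H^0$, for large $M$.
This is $\Hom(K,\C^M)/GL(K)$, with $\cE=[K\to\C^M]$.

By classical invariant theory, the invariants are obtained by contracting each $K^*$ occurring in a factor $\cE^*$ either with a $K$ in a factor $\cE$, or with the matrix $K\to\C^M$.
Filter by the number of contractions of the first kind.
Each factor $\cE^*$ not involved in one contributes the acyclic complex $(\C^M)^*\to(\C^M)^*$.
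Only the $s!$ complete matchings remain, and they are the leading terms of the permutations.
\end{proof}

\subsection{The action of the classical operators}

\begin{prop}\label{prop:action}
The algebra $\sR$ acts on $E_1(\cN)$, naturally in $\cN$, and on $E_1(\QQ)$ it acts by multiplication. Moreover:
\begin{enumerate}
\item In the description of proposition \ref{prop:geometry}, the generators act by functions which depend only on $\cF|_{D-0}$ and on the tautological covector in $R\Gamma(D-0,\End\cF)$.
\item If $E_1(\cN)$ is generated over $\sR$ in defect zero, then $(E_1(\cN),d_1)$ is a dg module over $(\sR,d_1)$.
\end{enumerate}
\end{prop}
\begin{proof}
The invariant form identifies $T^*(\fL[1])$, with positions $(c,j)$ and momenta $(\del/\del c,b)$, with $(\fg[\epsilon]\otimes H)[1]$.
The transfer morphism provides $\fg\otimes\cA$-valued functions $\mathbf c,\mathbf b$ on this space, whose BRST variations are $\dbar\mathbf c+\frac12[\mathbf c,\mathbf c]$ and $\dbar\mathbf b+[\mathbf c,\mathbf b]$.
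Let $Y$ be a generator of $\sR$ with $n$ letters $b$.
Substitute $\mathbf c,\mathbf b$ into $Y$ and project equivariantly onto $\C\subset\cA^0$.
This gives a cocycle on $T^*(\fL[1])$ of degree $n$ in the momenta, which reduces to $Y$ when $j=\del/\del c=0$.
It is a series of supertraces, and it does not involve $c_0$, by the argument of lemma \ref{lem:theta}.
Let $\widehat Y$ be its normal ordering.
Only finitely many terms act on each weight space, so $\widehat Y$ acts on $\cK(\cN)$.

Consider any normally ordered series of products of supertraces, not involving $c_0$, of order at most $n$ in the momenta.
It raises $p$ by at most $n$.
On \eqref{eqn:gr} it acts as multiplication by an element of $\cS$, namely its part of order $n$ with $j$ and the $\del/\del c_\alpha$, $\alpha\neq0$, set to zero.
In particular the $\widehat Y$ commute on $E_1(\cN)$, and this defines the action of $\sR$.
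Claim (1) holds because $\mathbf b$ is the tautological covector and $\del_\alpha\mathbf c$ represents the Atiyah class of $\cF|_{D-0}$.

For (2), let $\mathcal B$ be the cohomology of the algebra of formal products of supertraces in the generators of $\cS$.
It acts on $E_1(\cN)$, and setting $\rho=0$ gives a retraction $\mathcal B\to\sR$.
The commutator $[Q,\widehat Y]$ is a series of the kind just considered.
It has order at most $n-1$, because the symbol of $\widehat Y$ is a cocycle.
So $[d_1,Y]$ is multiplication by a class $Y'\in\mathcal B$.
Applying it to $1\in E_1(\QQ)$ shows that $Y'$ maps to $d_1Y\in\sR$.
It remains to see that the kernel of $\mathcal B\to\sR$ acts by zero.

The algebra $\mathcal B$ is free on the cohomology of the complex of cyclic words.
Filter the subcomplex of words containing $\rho$ by the number $s\geq1$ of letters $\rho$.
The graded piece is the space of cyclic coinvariants in the $s$th tensor power of the cobar complex of $\cO[\epsilon]$.
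The cohomology of the cobar complex is $\op{Ext}_{\cO[\epsilon]}(\C,\C)=\C[b_0,\psi,\chi]$, which has defect zero, while $\rho$ has defect $-1$.
So the kernel of $\mathcal B\to\sR$ is generated by classes of negative defect.
Under the hypothesis of (2), $E_1(\cN)$ has no elements of negative defect.
These classes therefore kill the generators of $E_1(\cN)$, and since they commute with $\sR$ they act by zero.
\end{proof}

\section{Pointlike instantons}\label{s:hecke}

\subsection{The rank stratification}

Put
\[
I_n=f^-_{n*}\QQ\otimes\LL^{Nn+n(n+1)/2},
\]
so that $I_0=\QQ$.
The map $f_n^-$ is a small resolution of the locus of corank $\geq n$, so $I_n$ is a shift and twist of its intersection complex.
At a point of corank $r$ the fiber is a Grassmannian, and the stalk of $I_n$ is $\Lambda^n(\LL^{N+1}\oplus\cdots\oplus\LL^{N+r})$.

\begin{thm}[{\cite{RWW}, \cite[(5.1)]{Raicu}}]\label{thm:raicu}
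The $D$-module $R^i\iota_*\cO_{U^\circ}$ vanishes unless $i=Nn$ with $0\leq n\leq k$.
In that case it is the intersection cohomology module of the locus of corank $\geq n$.
\end{thm}

The first part of the next lemma is a version of Jiang's formula for Quot schemes \cite{Jiang}.

\begin{lem}\label{lem:strata}
\begin{enumerate}
\item $f^+_{n*}\QQ\otimes\LL^{n(n+1)/2}\cong\bigoplus_{l\leq n}I_l\otimes\Lambda^{n-l}(\LL\oplus\cdots\oplus\LL^N)$.
\item The truncations of $\iota_*\QQ$ form an increasing filtration with quotients $I_n[n]$.
\item As a map of constructible complexes, the connecting map $I_n\to I_{n-1}$ is a nonzero multiple of the map given by the incidence correspondence $S_{n-1}\subset S_n$.
\end{enumerate}
\end{lem}
\begin{proof}
The strata of $U$ are simply connected.
By the decomposition theorem, the left side of (1) is therefore determined by its stalks.
These are $\Lambda^n(\LL\oplus\cdots\oplus\LL^{N+r})$, which proves (1).

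Theorem \ref{thm:raicu} gives (2) up to Tate twists.
The stalk of $\iota_*\QQ$ in corank $r$ is the cohomology of the variety of injections $\C^r\to\C^{N+r}$, namely $\bigoplus_n\Lambda^n(\LL^{N+1}\oplus\cdots\oplus\LL^{N+r})[n]$.
This fixes the twists, by induction on $n$.

For (3), let $\Sigma_n=\cG_n^-\times_\cP U$.
Maps $I_n\to I_{n-1}$ are Borel--Moore classes on $\Sigma_n\times_U\Sigma_{n-1}$ of complex dimension $\dim U-n(N+n)+n-1$, see \cite[\S8.6]{CG}.
The part of this fiber product over corank $r\geq n$ has dimension
\[
\dim U-r(N+r)+n(r-n)+(n-1)(r-n+1).
\]
This takes the required value at $r=n$ and is strictly decreasing in $r$.
So the incidence correspondence spans the space of maps.
To see that the connecting map is nonzero, take the costalk at the origin of a slice transverse to the stratum of corank $n$.
For $\iota_*\QQ$ it vanishes.
For $I_l[l]$ it is the cohomology of $\op{Gr}(l,n)$, shifted so as to start in degree $2Nn+n^2+(n-l)^2$.
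The class with $l=n$ can therefore cancel only against $l=n-1$.
\end{proof}

\subsection{The Hecke recursion}

The following is the main step of the proof.

\begin{prop}\label{prop:hecke}
There is an isomorphism of graded $\sR$-modules
\[
E_1(f^-_{n*}\QQ\otimes\LL^{Nn})\cong E_1(f^+_{n*}\QQ)\langle Nn\rangle .
\]
\end{prop}
\begin{proof}
It is enough to prove this with the central variables restored, since we may then divide by them.
Let $i$ be the inclusion of the origin in $D$, and consider triangles
\[
\cF'\to\cF\to i_*S
\]
with $S$ a vector bundle of rank $n$.
Such a triangle is determined by $\cF$ and a map $\cF|_0\to S$.
By duality for $i$, it is also determined by $\cF'$ and a map $S'[1]\to\cF'|_0$, where $S'=S\otimes\Lambda^2(\fm/\fm^2)$.
The complex $i^*i_*S$ has cohomology $S'$, $S\otimes\fm/\fm^2$, $S$ in degrees $-2,-1,0$.
By the long exact sequence, the following conditions are equivalent:
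\begin{itemize}
\item both $\cF|_0$ and $\cF'|_0$ lie in $\cP$;
\item $\cF|_0$ lies in $\cP$, and $H^0(\cF|_0)\to S$ is surjective;
\item $\cF'|_0$ lies in $\cP$, and $S'\to H^{-1}(\cF'|_0)$ is injective.
\end{itemize}
This gives a $GL_2$-equivariant isomorphism $J_{\cG^+_n}\cong J_{\cG^-_n}$.

The map $\cF'\to\cF$ is an isomorphism on $D-0$.
So the normal complexes $\mathsf N_{\cG_n^\pm}$ agree, and by proposition \ref{prop:action}(1) so do the actions of $\sR$.
The determinant of $i^*i_*S$ is canonically trivial, so $\det\cF'|_0=\det\cF|_0$.
Since $S'=S\otimes\det^{-1}$, equation \eqref{eqn:canonical} gives
\[
K_{f_n^-}=K_{f_n^+}\otimes{\det}^{Nn},\qquad\dim f_n^-=\dim f_n^+-2Nn .
\]
By proposition \ref{prop:geometry}, $E_1(f^-_{n*}\QQ)$ is obtained from $E_1(f^+_{n*}\QQ)$ by shifting $(\deg,p,w)$ by $(-2Nn,2Nn,Nn)$.
This is the assertion.
\end{proof}

Let $\Xi=\bigoplus_{m\geq1}\bigoplus_{i=1}^N\LL^i\langle Nm\rangle$, regarded as a graded vector space.
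Its basis vector $\xi_{i,m}$ has degree $2i$, weight $Nm$, and defect zero.

\begin{cor}\label{cor:even}
There is an isomorphism of $\sR$-modules $E_1(I_n)\cong\sH\otimes\sR\otimes\Lambda^n\Xi$.
The projection $(E_1(I_n),d_1)\to E_1(I_n)/\sI E_1(I_n)$ is a quasi-isomorphism.
In particular
\[
H^\bullet(\Obs(I_n))\cong\sH\otimes\C[x]\otimes\Lambda^n\Xi
\]
lies in even degrees.
\end{cor}
\begin{proof}
Proposition \ref{prop:hecke} and lemma \ref{lem:strata}(1) give
\[
E_1(I_n)\cong\bigoplus_{l\leq n}E_1(I_l)\otimes\Lambda^{n-l}(\LL\oplus\cdots\oplus\LL^N)\langle Nn\rangle .
\]
For $n\geq1$ the term $l=n$ is shifted up in weight, so by iteration this determines $E_1(I_n)$ from $E_1(I_0)=\sH\otimes\sR$.
The spaces $\Lambda^n\Xi$ obey the same recursion, because $\Xi=(\Xi\oplus\LL\oplus\cdots\oplus\LL^N)\langle N\rangle$.
This proves the first claim.

By proposition \ref{prop:action}(2), $E_1(I_n)$ is now a dg module over $\sR$.
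Since $d_1$ raises the defect, it takes each generator into the submodule generated by the generators of smaller weight.
Filter by the weight of the generators and apply proposition \ref{prop:infinite}.
The second page is then even, so the spectral sequence degenerates.
\end{proof}

\section{Relationship to the Koszul complex}\label{s:koszul}

We can now state the main result.

\begin{thm}\label{thm:main}
For every $N\geq2$ there is an isomorphism
\[
H^\bullet(\Obs_N,Q)\cong H^\bullet(\Kos_N)
\]
of vector spaces graded by degree and weight, where $\Kos_N$ is the complex \eqref{eqn:kos}.
The group $GL_2$ acts on the part of weight $w$ by $\det^w$.
The kernel of $\C[x]=H^\bullet(\Obs_\infty)\to H^\bullet(\Obs_N)$ is the ideal generated by the differentials of the $\xi_{i,m}$.
\end{thm}

Two things remain to be shown.
We must identify the connecting maps between the spaces $H^\bullet(\Obs(I_n))$, and we must rule out higher differentials.

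\subsection{Comparison with de Rham cohomology}

Deform the differential of $\Obs(\cN)$ by adding $d$.
The deformed complex is graded by the total degree $\deg+2w$.
We denote its cohomology by $H_{dR}(\cN)$.

\begin{lem}\label{lem:dR}
The deformed complex is naturally quasi-isomorphic to the cone of $c_1(\cE)$ acting on the de Rham complex of $\cN$ over $U$.
The quasi-isomorphism sets to zero all letters with a derivative.
It takes $\lambda(y)$ to $y^N+c_2(\cE)y^{N-2}+\cdots$, for a suitable normalization of Chern classes.
\end{lem}
\begin{proof}
The operators $Q_0$ and $d$ preserve the number of derivatives, and the $Q_\ell$ with $\ell\geq1$ raise it.
Let $\kappa=\sum_{\alpha\neq0}c_\alpha\,\del/\del b_\alpha$.
Then $[Q_0+d,\kappa]$ is the number of letters with a derivative, plus a term that lowers $\#b$.
So the subcomplex with at least one derivative is acyclic.
In the quotient, the ideal generated by $\eta$ and $d\eta$ is acyclic by the same argument.
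What remains is the Weil model for the $G$-equivariant de Rham complex of $\widetilde\cN$, modulo the non-zero-divisor $\str d\gamma=c_1(\cE)$.
The last claim is the Chern--Weil formula.
\end{proof}

The deformed differential does not lower the weight.
Let $\Fil_e\subset H_{dR}(\cN)$ consist of the classes represented by cocycles all of whose components have degree $\leq2e$.
In each total degree this is the filtration by weight.
If $H^\bullet(\Obs(\cN))$ is even, the associated spectral sequence degenerates, and
\begin{equation}\label{eqn:grfil}
H^{2e}(\Obs(\cN))=\gr_e^{\Fil}H_{dR}(\cN).
\end{equation}
A morphism $\cN\to\cN'[2s]$ takes $\Fil_e$ to $\Fil_{e+s}$.

\begin{lem}\label{lem:fil0}
On $H_{dR}(\QQ)=\sH\otimes\C[r]$, the filtration is the multiplicative one in which each $r_m$ has level one and $\sH^{2s}$ has level $s$.
\end{lem}
\begin{proof}
Fix $m_1,\ldots,m_e$, and consider the part of $(\Obs_\infty,Q+d)$ of weight $\geq\sum m_i$.
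Filter it by $p-2w$.
The first page is the corresponding part of $(\sR,d_1+d)$, and the second page is even by proposition \ref{prop:infinite}.
So the cocycle $\prod(r_{m_i}-x_{m_i})$ of lemma \ref{lem:burgers} lifts to a $(Q+d)$-cocycle.
The correction terms have smaller $p-2w$ than a polynomial in $b_0$ of the same total degree, so they contain derivatives.
By lemma \ref{lem:dR} the lift represents $\prod r_{m_i}$, which therefore lies in $\Fil_e$.
The classes in $\sH^{2s}$ act by morphisms $\QQ\to\QQ(s)[2s]$.
Thus $\Fil$ contains the stated filtration, and the two have the same dimensions by \eqref{eqn:grfil} and corollary \ref{cor:even}.
\end{proof}

The proof shows that the symbol of $r_m$ is $x_m$, up to a sign which we suppress.

\subsection{The connecting maps}

The cohomology of $\Sigma_n$ is the polynomial algebra on the Chern classes of $V^{-1}$, $\cE$, and $S$.
Multiplying by the Vandermonde determinant in the Chern roots $y_1,\ldots,y_n$ of $S$ identifies
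\[
H_{dR}(I_n)=\sH\otimes\Lambda^n_{\C[r]}\,\C[r][y].
\]
Write $\Res$ for the coefficient of $y^{-1}$.
The incidence variety over $\Sigma_{n-1}$ is the zero locus of a section of $\Hom(S_n/S_{n-1},V^0)$ on the projective bundle of $V^{-1}/S_{n-1}$.
So the direct image along it is
\[
\phi\mapsto\pm\Res_{y_n}\phi\cdot\lambda(y_n)\prod_{i<n}(y_n-y_i).
\]
By lemma \ref{lem:strata}(3), the connecting map $H_{dR}(I_n)\to H_{dR}(I_{n-1})$ is therefore a nonzero multiple of contraction with the functional $\phi\mapsto\Res\lambda\phi$.

Similarly, let $J=(J_1>\cdots>J_n\geq0)$.
Multiplying by the corresponding Schur class of $S$ and taking the direct image along $f_n^-$ gives a morphism $I_n\to\LL^{-|J|}$.
By iterating the formula above, it acts up to sign as
\begin{equation}\label{eqn:gysin}
\phi_1\wedge\cdots\wedge\phi_n\mapsto\det\big(\Res y^{J_a}\lambda\phi_b\big)_{a,b}.
\end{equation}

We now choose a basis of $\C[r][y]$.
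Let $(-)_+$ denote the polynomial part of a Laurent series in $y^{-1}$, and define
\[
\sum_{m\geq0}\varphi_mt^m=\exp\sum_{m\geq1}(\lambda^m)_+\,t^m/m .
\]
The polynomial $\varphi_m$ is monic of degree $Nm$.
So the elements $\xi_{i,m}=-y^{i-1}\varphi_{m-1}$, for $1\leq i\leq N$ and $m\geq1$, form a basis over $\C[r]$.
Let $x(\zeta)=\sum x_m\zeta^{-m}$, let $\sigma$ be a primitive $N$th root of unity, and define $W_{a,m}\in\C[x]$ by
\begin{equation}\label{eqn:W}
\prod_{s=1}^N\big(1-x(\sigma^s\zeta)/y\big)^{-1}=1+\sum_{a,m\geq1}W_{a,m}\,y^{-a}\zeta^{-Nm}.
\end{equation}

\begin{lem}\label{lem:symbol}
For $s\geq0$, the element $\Res y^s\lambda\,\xi_{i,m}$ lies in $\Fil_{i+s}$ and has symbol $W_{i+s,m}$.
\end{lem}
\begin{proof}
Integration by parts and the substitution $\lambda=\zeta^N$ show that the coefficient of $y^{-a}$ in $\lambda^m/m$ is $-\frac Na[\zeta^{-Nm}]\,y(\zeta)^a$, for $a\geq1$.
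Therefore
\[
(1-t\lambda)\sum_m\varphi_mt^m=\exp\sum_{a,m\geq1}\frac Na\,y^{-a}t^m\,[\zeta^{-Nm}]\,y(\zeta)^a .
\]
The coefficient of $y^{-i-s}t^m$ on the left is $\Res y^s\lambda\,\xi_{i,m}$.
On the right it has degree at most $i+s$ in the $r$'s, and its top part is obtained by replacing $y(\zeta)$ with $x(\zeta)$.
With $t=\zeta^{-N}$, the right side then becomes \eqref{eqn:W}.
\end{proof}

\begin{prop}\label{prop:connecting}
The complex $\bigoplus_nH^\bullet(\Obs(I_n))[n]$, with the connecting maps as differential, is isomorphic to $\sH\otimes\Kos_N$.
\end{prop}
\begin{proof}
Let $\Fil'$ be the filtration of $H_{dR}(I_n)$ which extends that of lemma \ref{lem:fil0} multiplicatively, with $\xi_{i,m}$ in level $i$.
We claim that $\Fil=\Fil'$.

Consider the map of free $\C[x]$-modules $\xi_{i,m}\mapsto\sum_{s\geq0}W_{i+s,m}\,e_s$.
By \eqref{eqn:W}, $W_{a,m}=0$ for $a>Nm$ and $W_{Nm,m}=x_1^{Nm}$.
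So the last nonzero term in the image of $\xi_{i,m}$ is $x_1^{Nm}e_{Nm-i}$.
The indices $Nm-i$ are distinct, so this map and all of its exterior powers are injective.
By lemma \ref{lem:symbol}, its $n$th exterior power is the symbol of the family of maps \eqref{eqn:gysin}.
Hence, if $v\notin\Fil'_e$, then for some $J$ the image of $v$ is not in $\Fil_{e+|J|}$, and so $v\notin\Fil_e$.
Thus $\Fil\subset\Fil'$.

The element $\xi_{i,m}$ has total degree $2(Nm+i)$.
So, by \eqref{eqn:grfil} and corollary \ref{cor:even}, the two filtrations have the same dimensions in each total degree, and the claim follows.

Passing to the associated graded and rescaling each term, the connecting maps become the Koszul differential $\xi_{i,m}\mapsto W_{i,m}$.
By Newton's identities, $W_{i,m}$ equals $\frac Ni[\zeta^{-Nm}]\,x(\zeta)^i$ modulo the ideal generated by the $W_{i',m'}$ with $i'<i$.
A triangular change of the odd generators now gives \eqref{eqn:kos}.
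\end{proof}

\subsection{There are no higher differentials}

\begin{proof}[Proof of theorem \ref{thm:main}]
The complex $\Obs(\iota_*\QQ)$ has two filtrations, by $p$ and by the index $n$ of lemma \ref{lem:strata}(2).
Only boundedly many $n$ matter in the stable range, since $I_n[n]$ is a $D$-module placed in degree $Nn$.
Split the two filtrations simultaneously and $GL_2$-equivariantly.
The homological perturbation lemma then gives a bifiltered homotopy equivalence with
\[
E=\bigoplus_nE_1(I_n)[n],\qquad\text{with differential }\sum_{(a,b)\neq(0,0)}D_{a,b},
\]
where $D_{a,b}$ lowers $p$ by $a\geq0$ and $n$ by $b\geq0$.

Measure the defect in each $E_1(I_n)$ before the shift by $[n]$.
Then $D_{a,b}$ raises the defect by $2a+b-1$, which is positive unless $(a,b)=(0,1)$.
By corollary \ref{cor:even} the defect is nonnegative on $E$, and every element of positive defect lies in $\sI E$.
So every $D_{a,b}$ other than $D_{0,1}$ has image in $\sI E$.
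The map $D_{0,1}$ is induced by the morphisms $I_n\to I_{n-1}$, so it is $\sR$-linear.
It follows that the projection
\[
E\to(E/\sI E,\ D_{0,1})
\]
is a cochain map.
By corollary \ref{cor:even} it is a quasi-isomorphism on each quotient of the filtration by $n$.
Hence it is a quasi-isomorphism, and its target is the complex of proposition \ref{prop:connecting}.

Together with proposition \ref{prop:open}, this gives
\[
\sH\otimes H^\bullet(\Obs_N)\cong\sH\otimes H^\bullet(\Kos_N)
\]
in the stable range.
The range is arbitrary, and all graded pieces are finite dimensional, so we may cancel the Poincar\'e series of $\sH$.
The group $GL_2$ acts on $E/\sI E$ by powers of $\det$, which gives the second claim.
Finally, the map from $\Obs_\infty$ factors through the term $n=0$, which gives the last claim.
\end{proof}

\section{Confinement and the example of $SU(2)$}\label{s:examples}

\subsection{Holomorphic confinement}

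\begin{cor}
Every class in $H^\bullet(\Obs_N)$ is $SL_2$-invariant and is killed by translations.
The part of weight $w$ has dimension at most $\exp(O(\sqrt w))$.
The classes of degree $2w$ are spanned by $1,x_1,\ldots,x_1^{N-1}$.
\end{cor}
\begin{proof}
Translations have weight $\frac12$, while $\Kos_N$ has only integral weights.
The dimensions are bounded by the coefficients of $\prod_m(1+q^{Nm})^N/(1-q^m)$.
The only monomials with $\deg\geq2w-1$ are $x_1^a$ and $x_1^a\xi_{N,1}$.
\end{proof}

The last statement recovers the description of the chiral ring in \cite{CDSW}.
It was not used in the proof, so it is an independent check of the theorem.

\subsection{The vacua}

An instanton has weight $N$ and degree $2N$, the charges of $x_1^N$.

\begin{cor}
The space $H^\bullet(\Obs_N)$ carries a differential $\sum_{n\geq1}\Lambda^nQ^{(n)}$, with $Q^{(n)}$ of weight $-Nn$ and degree $1-2Nn$, whose cohomology for $\Lambda\neq0$ is $\C[x_1]/(x_1^N-\Lambda)$.
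In particular, for every $N\geq2$ there are infinitely many independent odd classes, and none of them comes from infinite rank.
\end{cor}
\begin{proof}
Deform \eqref{eqn:kos} by $\xi_{N,1}\mapsto x_1^N-\Lambda$.
Modulo this non-zero-divisor, $x_1$ is invertible.
Every other $\xi_{i,m}$ maps to $i\,x_1^{i-1}x_{Nm-i+1}$ plus a polynomial in earlier variables, and $Nm-i+1$ runs once through the integers $\geq2$.
So the deformed complex has the stated cohomology.
The perturbation lowers the weight, so it transfers to $H^\bullet(\Kos_N)$.
The classes $x_m$ with $N\nmid m$ are independent, and all but finitely many of them must cancel against odd classes.
Finally, $H^\bullet(\Obs_\infty)$ is even.
\end{proof}

This shows that the cancellation proposed in \cite{BGKWWY} is algebraically possible in all weights.
We expect, but have not proved, that physical instantons induce this differential.

\subsection{The group $SU(2)$}

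For $N=2$ the generators $\xi_{1,m}$ eliminate the $x_{2m}$.
Writing $\xi_m=\xi_{2,m}$, we are left with
\[
\xi_1\mapsto x_1^2,\qquad\xi_2\mapsto2x_1x_3,\qquad\xi_3\mapsto2x_1x_5+x_3^2,\qquad\ldots
\]
With $s$ recording the degree and $q$ the weight, the Poincar\'e series begins
\[
1+s^2q+s^2q^3+(s^2+s^5)q^5+s^4q^6+(s^2+s^5)q^7+(s^4+s^7)q^8+\cdots .
\]
The first fortuitous class is $2x_3\xi_1-x_1\xi_2$.
By \cite{FS}, the classes which come from infinite rank are counted by the Rogers--Ramanujan series
\[
\sum_{e\geq0}\frac{s^{2e}q^{2e^2-e}}{(1-q^2)(1-q^4)\cdots(1-q^{2e})}.
\]
Up to regrading, this Koszul complex is the one conjectured in \cite{GOR} to compute the stable Khovanov homology of torus knots.
We do not know a direct explanation of this coincidence.

\begin{thebibliography}{99}
\bibitem{Bar} V. Baranovsky, \emph{Moduli of sheaves on surfaces and action of the oscillator algebra}, J. Differential Geom. 55 (2000).
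\bibitem{Bry} J.-L. Brylinski, \emph{A differential complex for Poisson manifolds}, J. Differential Geom. 28 (1988).
\bibitem{BG} K. Budzik and D. Gaiotto, \emph{Geometric quantization of the giant graviton master moduli space}, arXiv:2611.18539.
\bibitem{BGKWWY} K. Budzik, D. Gaiotto, J. Kulp, B. R. Williams, J. Wu, and M. Yu, \emph{Semi-chiral operators in 4d $\cN=1$ gauge theories}, arXiv:2306.01039.
\bibitem{BK} K. Budzik and J. Kulp, \emph{Loop corrected supercharges from holomorphic anomalies}, arXiv:2512.07771.
\bibitem{CDSW} F. Cachazo, M. R. Douglas, N. Seiberg, and E. Witten, \emph{Chiral rings and anomalies in supersymmetric gauge theory}, JHEP 12 (2002) 071.
\bibitem{CL} C.-M. Chang and Y.-H. Lin, \emph{Holographic covering and the fortuity of black holes}, arXiv:2402.10129.
\bibitem{CG} N. Chriss and V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.
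\bibitem{ESW} C. Elliott, P. Safronov, and B. R. Williams, \emph{A taxonomy of twists of supersymmetric Yang--Mills theory}, Selecta Math. 28 (2022).
\bibitem{FHK} G. Faonte, B. Hennion, and M. Kapranov, \emph{Higher Kac--Moody algebras and moduli spaces of $G$-bundles}, Adv. Math. 346 (2019).
\bibitem{FS} B. Feigin and A. Stoyanovsky, \emph{Quasi-particles models for the representations of Lie algebras and geometry of flag manifold}, arXiv:hep-th/9308079.
\bibitem{GL} D. Gaiotto and J. H. Lee, \emph{The giant graviton expansion}, JHEP 08 (2024) 025.
\bibitem{GOR} E. Gorsky, A. Oblomkov, and J. Rasmussen, \emph{On stable Khovanov homology of torus knots}, Exp. Math. 22 (2013).
\bibitem{Jiang} Q. Jiang, \emph{On the Chow theory of Quot schemes of locally free quotients}, arXiv:2010.10734.
\bibitem{Kaj} H. Kajiura, \emph{Noncommutative homotopy algebras associated with open strings}, Rev. Math. Phys. 19 (2007).
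\bibitem{Khan} A. Z. Khan, \emph{Lie algebra cohomology and Seiberg--Witten theory}, arXiv:2611.29713.
\bibitem{Laumon} G. Laumon, \emph{Sur la cat\'egorie d\'eriv\'ee des $D$-modules filtr\'es}, Lecture Notes in Math. 1016, Springer, 1983.
\bibitem{Lee} J. H. Lee, \emph{Trace relations and open string vacua}, JHEP 02 (2024) 224.
\bibitem{LLC} B. Li, K. Liu, and C.-M. Chang, \emph{Holomorphic Feynman diagrams in four dimensions and the quantum BPS ring}, arXiv:2611.24160.
\bibitem{LQ} J.-L. Loday and D. Quillen, \emph{Cyclic homology and the Lie algebra homology of matrices}, Comment. Math. Helv. 59 (1984).
\bibitem{Nak} H. Nakajima, \emph{Heisenberg algebra and Hilbert schemes of points on projective surfaces}, Ann. of Math. 145 (1997).
\bibitem{Raicu} C. Raicu, \emph{Characters of equivariant $D$-modules on spaces of matrices}, Compos. Math. 152 (2016).
\bibitem{RWW} C. Raicu, J. Weyman, and E. E. Witt, \emph{Local cohomology with support in ideals of maximal minors and sub-maximal Pfaffians}, Adv. Math. 250 (2014).
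\bibitem{Saito} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).
\bibitem{TV} B. To\"en and M. Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).
\bibitem{Ts} B. Tsygan, \emph{The homology of matrix Lie algebras over rings and the Hochschild homology}, Russian Math. Surveys 38 (1983).
\bibitem{W} B. R. Williams, \emph{A complex geometric perspective on the $a,c$ anomalies}, arXiv preprint, April 2024.
\bibitem{Zeng} K. Zeng, \emph{Twisted holography and celestial holography from boundary chiral algebra}, arXiv:2302.06693.
\end{thebibliography}

\end{document}
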